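\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Hyperbolicity and symbolic extensions]{Density of hyperbolicity and symbolic extensions for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the diffeomorphisms satisfying Axiom~A and having no cycles are $C^1$-dense on every closed surface, as conjectured by Smale. As a consequence, the existence of a symbolic extension is a $C^1$-generic property of the diffeomorphisms of a closed manifold if and only if the dimension is at most two.
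\end{abstract}

\maketitle

\section{Introduction}

Coding orbits by finitely many symbols is one of the basic ways of describing a chaotic system. For hyperbolic diffeomorphisms Markov partitions do this very efficiently, and one would like to know whether a typical diffeomorphism can be coded as well. We settle this question for surfaces in the $C^1$ topology by showing that a typical diffeomorphism is hyperbolic.

A \emph{symbolic extension} of a homeomorphism $f$ is a subshift on a finite alphabet that has $f$ as a topological factor. It is \emph{principal} if the factor map preserves the entropy of each invariant measure. All manifolds in this paper are closed and connected.

\subsection{Existence and non-existence of symbolic extensions}
The main criterion for existence is due to Boyle, D.~Fiebig, and U.~Fiebig.

\begin{thm}[\cite{BFF}]\label{t.bff}
Asymptotically $h$-expansive systems have principal symbolic extensions.
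\end{thm}

Diffeomorphisms are known to have symbolic extensions under two kinds of hypotheses. The first is regularity: Burguet~\cite{Bur} treated $C^2$ surface diffeomorphisms, and Luo and Yang~\cite{LY} recently treated all $C^{1,\alpha}$ maps. The second is a weak form of hyperbolicity: D\'iaz and Fisher~\cite{DF} obtained principal extensions for partially hyperbolic diffeomorphisms with one-dimensional center, and Liao, Viana, and Yang~\cite{LVY} for all diffeomorphisms away from homoclinic tangencies.

In the other direction, Downarowicz and Newhouse~\cite{DN} showed that symbolic extensions are absent for $C^1$-generic non-Anosov area-preserving surface diffeomorphisms. The same happens generically for robustly transitive sets with an indecomposable center bundle of dimension at least two~\cite{DF}. Asaoka proved the following.

\begin{thm}[\cite{Asa}]\label{t.asaoka}
If $\dim M\ge 3$, there is a non-empty open subset of $\Diff^1(M)$ whose generic element has no symbolic extension.
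\end{thm}

These results use tangencies that cannot be perturbed away. They leave open the case of surface diffeomorphisms that are not required to preserve area, where the existence of any robust obstruction to hyperbolicity is an old problem.

\subsection{Density of hyperbolicity}
We call a diffeomorphism \emph{hyperbolic} if it satisfies Axiom~A and has no cycles.

\begin{conj}[Smale, see \cite{ABCD}]
If $M$ is a surface, the hyperbolic diffeomorphisms are dense in $\Diff^1(M)$.
\end{conj}

The analogous statement fails in higher dimension \cite{AS,Sim} and, on surfaces, in the $C^2$ topology~\cite{New}. It holds for $C^1$ maps in dimension one~\cite{Jak}. Ma\~n\'e~\cite{Man} showed that a generic surface diffeomorphism is hyperbolic or has infinitely many sinks or sources. Pujals and Sambarino~\cite{PS} showed that a surface diffeomorphism that cannot be approximated by hyperbolic ones can be approximated by ones with homoclinic tangencies, and the remaining obstructions were classified in~\cite{ABCD}. The closest earlier results are Moreira's theorem that regular Cantor sets have no $C^1$-stable intersections~\cite{Mor}, which disposes of the tangencies of a given horseshoe, and its application to a class of skew products by Matheus, Moreira, and Pujals~\cite{MMP}. Our main result is the full conjecture.

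\begin{thma}
For every closed surface $M$, the diffeomorphisms that satisfy Axiom~A and have no cycles form an open and dense subset of $\Diff^1(M)$.
\end{thma}

By spectral decomposition and $\Omega$-stability one gets the following.

\begin{cor}
On an open and dense set of $C^1$ surface diffeomorphisms, the number of sinks and sources is finite and the topological entropy is locally constant.
\end{cor}

Theorem~A also answers the question we started with.

\begin{thmb}
On a closed surface, the diffeomorphisms with a principal symbolic extension contain an open and dense subset of $\Diff^1(M)$. For a closed manifold $M$, the diffeomorphisms with a symbolic extension are residual in $\Diff^1(M)$ if and only if $\dim M\le2$.
\end{thmb}

The proof of Theorem~A leaves the space of diffeomorphisms and returns to it only at the end. It has three parts.

First we add to a generic diffeomorphism very fine sawtooth shears of small slope, placed where domination fails. The result is a piecewise smooth homeomorphism which, like a Lozi map~\cite{Mis}, is \emph{uniformly} hyperbolic and folds only along finitely many curves (Sections~\ref{s.shears} and~\ref{s.models}). Related constructions for linear cocycles appear in~\cite{ABD}.

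Next we create finitely many sinks and sources, so that the chain recurrent set contains no stable or unstable arc (Section~\ref{s.holes}). The sinks come from flattening a fold, as in~\cite{Jak}.

Finally we move the chain recurrent set off the folding curves, after which the corners can be rounded (Section~\ref{s.singular}). This part combines a parameter exclusion with Moreira's idea~\cite{Mor} of accumulating a large distortion along many iterates of the tangency set.

The following question remains open.

\begin{que}
Let $\dim M\ge3$. If a $C^1$-generic diffeomorphism of $M$ has a symbolic extension, does it have a principal one?
\end{que}

\section{Background}

In this section we collect the facts we need on hyperbolicity, generic diffeomorphisms, and dimension. From now on $M$ is a Riemannian surface. Tangent planes at nearby points are identified by parallel transport or by a chart.

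\subsection{Hyperbolicity}
The chain recurrent set $\cR(f)$ of a homeomorphism depends upper semicontinuously on $f$ in the $C^0$ topology. A chain recurrent point in the basin of an attracting set belongs to that set. A diffeomorphism is hyperbolic exactly when $\cR(f)$ is a hyperbolic set, and this is an open condition. Hyperbolic sets may contain periodic sinks and sources; when both bundles are lines we speak of a \emph{saddle set}.

Consider a family of bi-infinite sequences $(A_n)$ of isomorphisms between Euclidean planes, bounded together with their inverses. It is \emph{hyperbolic} if there are invariant lines $E_n$ and $F_n$ that are respectively contracted and expanded at a uniform exponential rate. Then $E_n$ depends only on $(A_k)_{k\ge n}$, $F_n$ depends only on $(A_k)_{k<n}$, and their angle is bounded below. We use the following classical facts; see \cite{KH} for the general theory.

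\begin{itemize}
\item[(F1)] A continuous two-dimensional cocycle over a compact base, normalized so that $|\det|=1$, has a dominated splitting if and only if no non-zero vector has a bounded full orbit~\cite{DFLY}. A dominated cocycle is hyperbolic if every ergodic measure has one positive and one negative exponent.
\item[(F2)] Sequences all of whose segments of a large fixed length are close to segments of a given hyperbolic family form a hyperbolic family, with nearby lines $E_n,F_n$.
\item[(F3)] An ergodic measure of a $C^1$ diffeomorphism with two negative (positive) exponents is carried by a periodic sink (source).
\item[(F4)] A totally disconnected saddle set of $f$ has a neighborhood in which the maximal invariant set of every $g$ close to $f$ is a totally disconnected saddle set. (Take a neighborhood whose components are smaller than a common expansivity constant.)
\end{itemize}

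\subsection{Generic diffeomorphisms}
We need the following theorem of Pujals and Sambarino.

\begin{thm}[Theorem B in \cite{PS}]\label{t.ps}
Let $f$ be a $C^2$ surface diffeomorphism and let $\Lambda\subset\Omega(f)$ be a compact invariant set with a dominated splitting, all of whose periodic points are hyperbolic saddles. Then $\Lambda$ is the union of a hyperbolic set and of finitely many normally hyperbolic periodic circles carrying irrational rotations.
\end{thm}

\begin{prop}\label{p.generic}
A generic $f\in\Diff^1(M)$ has the following properties.
\begin{enumerate}
\item Its periodic orbits are hyperbolic.
\item Either $f$ is Anosov or $\cR(f)$ is nowhere dense.
\item Every compact invariant subset of $\cR(f)$ with a dominated splitting is hyperbolic.
\item If $\Lambda$ is a totally disconnected saddle set, the points whose orbit tends to $\Lambda$ in both directions lie in a countable union of totally disconnected compact sets.
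\end{enumerate}
\end{prop}

\begin{proof}
Item (1) is the Kupka--Smale theorem. Generically $\cR(f)=\Omega(f)$ by~\cite{BC}, and a generic surface diffeomorphism for which $\Omega(f)$ has interior is Anosov by~\cite{ABCD}. This gives (2).

Given countably many open sets, a generic $f$ belongs to each of them whose closure contains $f$. Let $U$ range over the finite unions of balls from a countable base, and let $\Lambda_U(f)$ be the maximal invariant set in $\overline U$.

For (3), note that $\cR(f)\cap\Lambda_U(f)$ is upper semicontinuous in $f$, so its domination and its hyperbolicity are open conditions. It is enough to see that the second is dense in the first. The $C^2$ Kupka--Smale diffeomorphisms without circles as in Theorem~\ref{t.ps} are dense, see~\cite{PS}. For such a map, remove the periodic sinks and sources from $\cR(f)\cap\Lambda_U(f)$. What remains is compact. Theorem~\ref{t.ps}, applied to the supports of ergodic measures, and (F1) show that it is a saddle set. Sinks and sources cannot accumulate on it, so only finitely many were removed.

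For (4), choose $U\supset\Lambda$ as in (F4) and let
$$Z_{U,n}(f)=\{x: f^j(x)\in\overline U\text{ for all }|j|\ge n\}.$$
These compact sets cover the points in question. For a closed disk $D$ from a countable base and a rational $\delta>0$, the condition that $Z_{U,n}(f)\cap D$ contain no continuum of diameter at least $\delta$ is open.

Suppose that $Z_{U,n}(f)$ contains a non-trivial continuum. The diameters of its iterates tend to zero in both directions. Hence it is an arc tangent both to the stable direction $E$, defined by the forward orbit, and to the unstable direction $F$, defined by the backward orbit. Its points are neither periodic nor in $\Lambda_U(f)$. So one of them has a small neighborhood $D$ such that, for $g$ close to $f$, the orbits of points of $Z_{U,n}(g)\cap D$ never return to $2D$.

Take coordinates $(x,y)$ in which $E$ and $F$ are almost horizontal on $2D$. Let $g=f\circ\phi$, where $\phi$ is supported in $2D$ and equals $(x,y+\frac tk\sin kx)$ on $D$, with $t$ small. A continuum in $Z_{U,n}(g)\cap D$ is an arc tangent to $F$ along which
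$$\operatorname{slope}E(\phi(z))=\operatorname{slope}F(z)+t\cos kx .$$
The fields $E$ and $F$ are uniformly continuous where they are defined. So for large $k$ no such arc has diameter at least $\delta$. Thus $f$ is in the closure of the open condition above for every $\delta$, contradicting genericity.
\end{proof}

\subsection{A zero-dimensional extension}
The next lemma is a variant of a construction of Kulesza~\cite{Kul}.

\begin{lem}\label{l.zero}
Let $X\subset M$ be compact, invariant, and nowhere dense. Let $Z\subset X$ be a countable union of totally disconnected compact sets that contains the periodic points of $X$. Then there are continuous functions $\varphi_1,\varphi_2,\dots$ on $M$, with zero sets $\Gamma_j$ in $X$, such that:
\begin{itemize}
\item each $\Gamma_j$ is totally disconnected and disjoint from $Z$;
\item the sets $f^n(\Gamma_j)$, $n\in\mathbb Z$, $j\ge1$, are pairwise disjoint;
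\item at any two distinct points of $X$ some $\varphi_j$ takes non-zero values of opposite signs.
\end{itemize}
\end{lem}

\begin{proof}
We show that a generic sequence in $C(X)^{\mathbb N}$ works, using classical facts from~\cite{HW}. We have $\dim X\le1$. Enlarge $Z$ by the zero-dimensional boundaries of a countable base of $X$; then $X\setminus Z$ is zero-dimensional. Not vanishing on a given totally disconnected compact set is an open and dense condition, which gives the first item.

A map from a compact subset of $X$ to $\mathbb R^2$ can be approximated by maps that miss the origin. Apply this to $(\varphi_j,\varphi_k\circ f^n)$: on $X$ if $j\ne k$, and, if $j=k$ and $n\neq0$, on countably many compact sets $D$ with $D\cap f^n(D)=\emptyset$ that cover the non-periodic points. This gives the second item. The third holds because a generic sequence is dense in $C(X)$.
\end{proof}

Let $\hat X$ be the set of pairs $(x,(s_{j,n}))$ with $x\in X$, $s_{j,n}=\pm1$, and $s_{j,n}\varphi_j(f^nx)\ge0$. The signs determine $x$, so $\hat X$ is compact and zero-dimensional, and each clopen subset is defined by finitely many signs. The map $f$ lifts to a homeomorphism $\hat f$ of $\hat X$. Under the projection $\pi:\hat X\to X$, an orbit has two lifts if it meets $\bigcup\Gamma_j$ and one otherwise.

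\section{Shears and hyperbolic cocycles}\label{s.shears}

In this section we prove the linear part of Theorem~A. Fix a non-Anosov $f$ as in Proposition~\ref{p.generic} and a $C^1$ neighborhood $\mathcal U$ of $f$. Fix $\epsilon\in(0,1/4)$ such that $g\circ\phi\in\mathcal U$ whenever $g$ is $C^1$-close enough to $f$, and $\phi$ is $C^0$-close enough to the identity with $\|D\phi-I\|<2\epsilon$.

A \emph{shear} is a non-zero linear map $B=e\otimes\xi$, that is $Bv=\xi(v)e$, with $\xi(e)=0$. A shear of $T_xM$ is \emph{available in time $n$} if
\begin{equation}\label{e.available}
\sum_{k=0}^{n-1}\|Df^k(x)\,B\,Df^k(x)^{-1}\|^{-1}>1/\epsilon .
\end{equation}
For $n=1$ this says that $\|B\|<\epsilon$. In general $B$ may be large, but it can be spread over $n$ small perturbations (Lemma~\ref{l.realize}).

A \emph{system of cells} is a finite family of compact sets $Q_i$, each contained in a chart, together with compact \emph{cores} $Q_i'\subset\inte Q_i$, integers $n_i\ge1$, and shears $B_i=e_i\otimes\xi_i$ that are constant in the charts. We require that $B_i$ be available in time $n_i$ at each point of $Q_i$, and that all the sets $f^k(Q_i)$, $0\le k<n_i$, be pairwise disjoint.

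Given a compact set $V$ and $\tau>0$, a sequence $(z_n,\sigma_n,A_n)$ with $A_n:T_{z_n}M\to T_{z_{n+1}}M$ is \emph{admissible} if $z_n\in V$, $\dist(f(z_n),z_{n+1})\le\tau$, and:
\begin{itemize}
\item if $z_n\in Q_i$, then $\sigma_n\in\{-1,0,1\}$ and $\|A_n-Df(z_n)(I+\sigma_nB_i)\|\le\tau$, with $\sigma_n\ne0$ when $z_n\in\inte Q_i'$;
\item if $z_n$ is in no cell, then $\sigma_n=0$ and $\|A_n-Df(z_n)\|\le\tau$.
\end{itemize}
Changing the sign of $\sigma_n$ amounts to composing with $I-2\sigma_nB_i$. For a hyperbolic sequence, a time $n$ with $z_n\in\inte Q_i'$ is \emph{reversing} if this map sends the vectors of $F_n$ to the opposite side of $E_n$.

\begin{prop}\label{p.linear}
There are a compact set $X$, obtained from $\cR(f)$ by removing the periodic sinks and sources and a hyperbolic set that is open in $\cR(f)$, and a system of cells, such that the following holds for small $\tau$ and small compact neighborhoods $V$ of $X$.
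\begin{enumerate}
\item[(a)] The bi-infinite admissible sequences form a hyperbolic family.
\item[(b)] If $z_n\in Q_i$, then $e_i$ lies neither in $E_n$ nor in $F_n$.
\item[(c)] Every such sequence that meets a cell has a reversing time.
\item[(d)] For $g$ close to $f$, the points whose $g$-orbit stays in $V\setminus\bigcup Q_i$ form a totally disconnected set.
\end{enumerate}
\end{prop}

\subsection{Two lemmas on shears}
The first lemma prevents cancellations.

\begin{lem}\label{l.junction}
There is $\theta>0$, depending only on $\epsilon$, with the following property. Let $P$ be a non-zero linear map between Euclidean planes, $u$ a unit vector in its source, and $\omega$ a unit covector on its target. Then there are shears $J,J'$ of norm less than $\epsilon$ such that $\|\omega J\|>\theta$, $|J'u|>\theta$, and for all choices of signs the numbers
$$|\omega(I\pm J)P(I\pm J')u|,\qquad\|\omega(I\pm J)PJ'\|,\qquad|JP(I\pm J')u|$$
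exceed $\theta\|P\|$. If $P$ has rank one, these inequalities follow from two satisfiable open conditions, one on $(J,\omega,\operatorname{im}P)$ and one on $(J',u,\ker P)$.
\end{lem}

\begin{proof}
For given $(P,u,\omega)$ none of these quantities vanishes for generic $(J,J')$, and compactness of $\{\|P\|=1\}$ gives $\theta$. If $P$ has rank one, each quantity is the product of a factor involving only $J$ and a factor involving only $J'$, and the same argument applies to each side separately.
\end{proof}

The second lemma uses the lack of domination to gain expansion. Let $A=Df/|\det Df|^{1/2}$, and write $A^{a,b}$ for its product from time $a$ to time $b$ along the orbit of a point $x$.

\begin{lem}\label{l.amplifier}
For every $K$ there is $L$ with the following property. Suppose that a unit vector $v\in T_xM$ satisfies $|A^{0,n}v|\le3$ for $|n|\le L$. Then there are times $-L-1\le a<j<b\le L$ and a shear $B$ at $f^j(x)$, available in time $b-j$, such that
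$$\|A^{j,b}BA^{a,j}\|>K\|A^{a,b}\|.$$
\end{lem}

\begin{proof}
Let $R_0=25K/\epsilon$. Suppose first that there are $-L\le a<0<b\le L$ for which $U=A^{a,0}$ and $U'=A^{0,b}$ have norm greater than $R_0$. If $v'$ is a unit vector orthogonal to $v$, then $|U^Tv'|=|U^{-1}v|\le3$. Inserting $I=vv^T+v'v'^T$ between $U'$ and $U$ gives $\|U'U\|\le3\|U\|+3\|U'\|$. Take $j=0$ and a shear of norm $\epsilon/2$ whose direction makes an angle of at least $\pi/4$ both with the long axis of the image of the unit disk by $U$ and with the direction most contracted by $U'$. Then
$$\|U'BU\|\ge\tfrac\epsilon4\|U\|\,\|U'\|>K\|U'U\|.$$

Otherwise, for $j=0$ or $j=-L$ we have $\|A^{j,j+k}\|\le R_0^2$ for $0\le k\le L$. Take $a=j-1$ and $b=j+L$. Any shear of norm $\epsilon L/(2R_0^4)$ is available in time $L$, and satisfies the inequality if $L$ is large.
\end{proof}

\subsection{Placing the shears}
Let $K$ be large in terms of $\theta$, and let $L$ be given by Lemma~\ref{l.amplifier}. Let $X_1$ be $\cR(f)$ minus the periodic sinks and sources. For $s>1$ let $Y(s)$ be the relatively open set of $x\in X_1$ at which some unit vector satisfies $|A^{0,n}v|<s$ for $|n|\le L$. The orbits of $X_1$ that avoid $Y(2)$ carry no bounded vector. By (F1) and Proposition~\ref{p.generic}(3) they form a saddle set $\Lambda_1$.

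The union of the unstable manifolds entirely contained in $\Lambda_1$ is a compact attracting set, since its local stable manifolds fill a neighborhood of it. So it is open in $\cR(f)$. The same holds for the union of the stable manifolds contained in $\Lambda_1$. Let $X$ be $X_1$ minus these two sets.

The set $\Lambda_1\cap X$ is totally disconnected. Indeed, suppose that it contains a non-trivial continuum. Either some small subcontinuum stays small under forward iteration, and is a stable arc, or the first iterates of definite size of smaller and smaller subcontinua accumulate on an unstable arc. Iterating such an arc and passing to a limit gives an entire stable or unstable manifold in $\Lambda_1\cap X$, which is impossible.

Let $\Lambda_*$ be the union of $\Lambda_1\cap X$ and the finitely many periodic orbits in $X$ of period at most $2L+3$. It is a totally disconnected saddle set. By Proposition~\ref{p.generic} we can apply Lemma~\ref{l.zero} with a set $Z$ that contains all orbits of $X$ tending to $\Lambda_*$ in both directions. This defines $\hat X$.

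Choose a clopen set $\hat Y$ with $\pi^{-1}(\overline{Y(2)})\subset\hat Y\subset\pi^{-1}(Y(3))$. Remove from it small clopen neighborhoods of its periodic points of period at most $2L+3$. Since these are saddles, any other orbit that met $\hat Y$ still meets what remains. Cover what remains by finitely many clopen subsets, each disjoint from its first $2L+3$ iterates. Go through them in order, keeping from each one the points whose orbit does not meet the part already kept within time $\pm(2L+3)$. This gives a clopen set of \emph{marks}, whose return times exceed $2L+3$, such that orbits without marks project into $\Lambda_*$. By the choice of $Z$,
\begin{equation}\label{e.marks}
\text{each lift of an orbit meeting $\textstyle\bigcup\Gamma_j$ has infinitely many marks.}
\end{equation}

To each mark we attach times $a<j<b$ and a shear $B$ as in Lemma~\ref{l.amplifier}, in a locally constant way. We call $B$ an \emph{amplifier}. Number the marks along an orbit by $m$. Let $T_m=A^{a_m,b_m}$, and write
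$$R_m=A^{j_m,b_m}BA^{a_m,j_m}=\|R_m\|\,u_m\otimes\omega_m ,\qquad \|R_m\|>K\|T_m\|,$$
with $u_m$ and $\omega_m$ of norm one. Inserting $I\pm B$ changes $T_m$ into $T_m\pm R_m$.

Let $P_m=A^{b_m,a_{m+1}}$. At the times $b_m$ and $a_{m+1}$ we place the shears $J'$ and $J$ that Lemma~\ref{l.junction} gives for $(P_m,u_m,\omega_{m+1})$. We call them \emph{junctions}. After a last mark we use the one-sided condition, with the stable direction of the half-orbit as $\ker P$. Before a first mark we use the unstable direction as $\operatorname{im}P$.

The junctions can also be chosen locally constant. First do so on clopen neighborhoods of the compact sets of last marks and of first marks. A long stretch without marks stays near $\Lambda_*$ except for a bounded time at its ends. Hence $P_m/\|P_m\|$ is close to a rank-one map whose kernel and image are the directions just mentioned, and these choices work for all long enough stretches. The shorter stretches are parametrized by finitely many clopen sets, on which we choose $J$ and $J'$ together.

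We have obtained finitely many clopen sets $\hat Q_i$, each carrying a shear $B_i=e_i\otimes\xi_i$ that is constant in a chart and available in some time $n_i$. The sets $\hat f^k(\hat Q_i)$, $0\le k<n_i$, are pairwise disjoint. Every orbit is outside all of them at infinitely many positive and negative times, which we call \emph{free}.

A \emph{standard sequence} is an orbit $(\hat x_n)$ together with a sign $\sigma_n=\pm1$ for each time at which $\hat x_n$ lies in some $\hat Q_i$. At such a time the sequence has \emph{label} $i$ and matrix $Df(x_n)(I+\sigma_nB_i)$. At other times its matrix is $Df(x_n)$.

\begin{lem}\label{l.standard}
The standard sequences form a hyperbolic family. At a time with label $i$ the vector $e_i$ is not in $E_n\cup F_n$, and the time of every amplifier is reversing. For a fixed orbit and time, the set of all possible $E_n$ and $F_n$ has upper box dimension at most $1/4$.
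\end{lem}

\begin{proof}
We first use the normalized matrices. Let $v$ be a unit vector at angle at most $\theta/10$ from $u_m$, and let $v'=(I\pm J)P_m(I\pm J')v$. Then $|v'|\le2\|P_m\|$ and $|\omega_{m+1}(v')|\ge\theta\|P_m\|/2$. So $(T_{m+1}\pm R_{m+1})v'$ makes an angle $O(1/(\theta K))$ with $u_{m+1}$, and for large $K$ its length is at least
\begin{equation}\label{e.gain}
64\,\|T_{m+1}\|\,\|P_m\|\ge64 .
\end{equation}
Thus the cones about the $u_m$ are invariant and expanded. The same holds backward for the cones of covectors about the $\omega_m$.

Together with the one-sided conditions, this gives in every sequence a vector whose length has lower limit zero in the past and is unbounded in the future. Since $|\det|=1$, no vector is bounded. By (F1) the cocycle over the compact space of standard sequences is dominated. The line $F$ lies in the cones above, and $E$ is the kernel of a covector in the dual cones.

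Consider an ergodic measure on this space, with projection $\nu$ to $X$. If marks have frequency zero, then $\nu$ is carried by the saddle set $\Lambda_*$. Suppose that they have frequency $q>0$. By \eqref{e.gain} the upper exponent exceeds that of $\nu$ by at least $q\log64$, and the sum of the exponents is unchanged. By (F3) the exponents of $\nu$ satisfy $\lambda^+\ge0\ge\lambda^-$. So in both cases there is one positive and one negative exponent, and the family is hyperbolic.

For large $K$ the inequalities of Lemma~\ref{l.junction} persist, with $\theta/2$, when $u_m$ and $\omega_{m+1}$ are moved by $O(1/(\theta K))$. They say that no shear annihilates $F$ or has its image in $E$. They also show that, for $v'\in F$, the $F$-component of $(T_m\pm R_m)v'$ has the sign of that of $\pm R_mv'$. So amplifiers are reversing.

Finally, there are $8^k$ choices of signs for the last $k$ marks before a given time. By \eqref{e.gain} and area preservation, each choice determines $F_n$ up to $O(64^{-2k})=O(8^{-4k})$. The same applies to $E_n$.
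\end{proof}

\subsection{Proof of Proposition~\ref{p.linear}}
On the surface the shears have to be switched off near the boundaries of the sets $\pi(\hat Q_i)$. We repair the damage with two further junctions.

The sets $\hat f^k(\hat Q_i)$, $0\le k<n_i$, are defined by the signs of $\varphi_j\circ f^n$ for $j\le j_*$ and $|n|\le n_*$, say. Let $\Gamma=\bigcup_{j\le j_*}\Gamma_j$. An orbit meets $\Gamma$ at most once.

Fix $x\in\Gamma$ and free times $n^-<-n_*$ and $n^+>n_*$. Choose shears $J_\pm$ of norm less than $\epsilon$ at $f^{n^\pm}(x)$, whose directions differ from all the lines $E_{n^\pm},F_{n^\pm}$ of standard sequences over $x$. Given $t_\pm\in(0,1)$, an \emph{exceptional sequence} is obtained from a standard sequence over $x$ as follows.
\begin{itemize}
\item At each of the times $n^\pm$ we may add a label for the shear $t_\pm J_\pm$, with any $\sigma\in\{-1,0,1\}$.
\item If both are added with $\sigma\ne0$, then at each time $|n|\le n_*$ we may use no label, or any label $i$ such that $f^n(x)\in\pi(\hat Q_i)$, with any $\sigma\in\{-1,0,1\}$.
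\end{itemize}
The standard past and future of such a sequence define lines $F_n$ and $E_n$.

We claim that for almost every $(t_-,t_+)$ all exceptional sequences satisfy $E_n\ne F_n$, and $e\notin E_n\cup F_n$ whenever a shear with direction $e$ labels the time $n$. In an affine coordinate on the projective line with the direction of $J_\pm$ at infinity, $I+\sigma t_\pm J_\pm$ is the translation by $\sigma t_\pm$.

Consider the condition $e\notin F_n$. If no new junction with $\sigma\neq0$ precedes $n$, it holds by Lemma~\ref{l.standard} and the choice of $J_\pm$. Otherwise take the first such junction, and fix the other parameter and the finitely many choices between that junction and $n$. The forbidden values of its parameter then lie in a translate of a set of dimension at most $1/4$. The condition $e\notin E_n$ is symmetric. In the same way, $E_n\ne F_n$ is either standard or forbids a difference of two such sets, which has measure zero. There are countably many conditions, so Fubini's theorem proves the claim.

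Fix such $t_\pm$. The standard sequences and the shifts of the exceptional ones form a compact space whose invariant measures are carried by the standard ones. By the claim and (F1) it is a hyperbolic family. By (F2), the same $n^\pm$ and $t_\pm J_\pm$ work for all points of $\Gamma$ near $x$. As $\Gamma$ is totally disconnected, we can take these data constant on each element of a finite clopen partition $\{\Gamma^l\}$ of $\Gamma$.

Let $\Sigma$ be the compact space of all standard sequences and all shifts of exceptional ones. For the same reasons it is hyperbolic, and it satisfies (b) at labelled times. A sequence of $\Sigma$ without labels lies over $\Lambda_*$. A sequence with a label has a reversing amplifier more than $n_*$ steps away from any visit to $\Gamma$. For orbits meeting $\Gamma$ this follows from \eqref{e.marks}, since far from the visit $E_n$ and $F_n$ are close to standard lines.

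Now let $r_1\gg r_2\gg r_3$ be small, and put $\varphi=\min_{j\le j_*}|\varphi_j|$. For the new junctions we take as cell and core the closed $2r_1$- and $r_1$-neighborhoods of $f^{n^\pm}(\Gamma^l)$. For the other shears we take the closed $2r_3$- and $r_3$-neighborhoods of
$$\{x\in\pi(\hat Q_i):\varphi(f^nx)\ge r_2\text{ for }|n|\le n_*\}.$$
All lifts of the points of this set lie in $\hat Q_i$. So the required disjointness holds, and we have a system of cells.

Let $r_1\to0$, with $r_2$, $r_3$, and then $\tau$ and $V$ sufficiently small at each stage. We check that every limit of admissible sequences, labelled by the cells they visit, belongs to $\Sigma$. The limit lies over an orbit of $X$. If $\varphi(z_k)\ge2r_2$ for $|k-n|\le n_*$, then the signs of the $\varphi_j(z_k)$ decide whether $z_n$ is in the interior of the core associated with $\hat Q_i$ or outside its cell. So the limit is standard, apart from labels of new junctions, unless the limit orbit meets some $\Gamma^l$, say at time $0$, and $\varphi(z_0)<2r_2$. In that case $z_{n^-}$ and $z_{n^+}$ are in the interiors of the cores of the new junctions, and the limit is exceptional.

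Items (a), (b), and (c) now follow for small $r_1$ from (F2) and compactness. Sequences that meet no cell lie in an arbitrarily small neighborhood of $\Lambda_*$, so (d) follows from (F4). \qed

\section{Piecewise hyperbolic models}\label{s.models}

In this section we realize the shears by piecewise smooth homeomorphisms and study their unstable arcs.

\subsection{Models}
Fix the cells, $\tau$, and $V$ of Proposition~\ref{p.linear}. We take $V$ so thin that every finite admissible sequence extends to a bi-infinite one, by jumping to $X$ at both ends. Only finitely many sinks and sources have an orbit not contained in $\inte V$, and we remove small neighborhoods of these orbits from $V$. Then $\cR(f)$ is the union of a compact invariant subset of $\inte V$ and a hyperbolic set disjoint from $V$. Let $V_0$ be a small compact neighborhood of the latter.

Let $\eta>0$ be small and let $\mathcal N$ be a small open $C^1$ neighborhood of $f$. For a Lipschitz function $h$ with compact support in $\bigcup\inte Q_i\setminus V_0$, let $\chi_h(z)=z+h(z)e_i$ on $Q_i$ and $\chi_h(z)=z$ elsewhere.

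\begin{defn}
A \emph{model} is a homeomorphism $G=g\circ\chi_h$, with $g\in\mathcal N$ of class $C^\infty$, such that the following hold.
\begin{itemize}
\item[(M1)] $|h|<\eta$, and on $Q_i$ the differential $dh$ stays at distance less than $\eta$ from the segment $[-\xi_i,\xi_i]$.
\item[(M2)] There is a finite graph $S\subset\bigcup\inte Q_i\setminus V_0$, whose edges in $Q_i$ are smooth arcs at angle less than $\eta$ from $e_i$. There are finitely many closures of open sets $D_\alpha$, covering $M$ and meeting each other only in $S$, such that $h$ agrees on $D_\alpha$ with a $C^\infty$ function $h_\alpha$ defined near $D_\alpha$.
\item[(M3)] $\cR(G)\cap V$ is the disjoint union of finitely many hyperbolic periodic sinks and sources that avoid $S$ and a compact set $\Lambda(G)$. At the points of $D_\alpha\cap Q_i$ near $\Lambda(G)$ we have $\|dh_\alpha-\sigma\xi_i\|<\eta$ for some $\sigma\in\{-1,0,1\}$, with $\sigma\ne0$ on $Q_i'$.
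\end{itemize}
The maps $G_\alpha=g\circ\chi_{h_\alpha}$ are the \emph{branches} of $G$. The model is \emph{generic} if no periodic orbit meets $S$, no orbit meets $S$ three times, and along an orbit segment joining two edges of $S$ the branches map the first edge transversally to the second.
\end{defn}

We take $\eta$ and $\mathcal N$ so small that $\cR(G)\subset\inte V\cup\inte V_0$, that the part of $\cR(G)$ in $V_0$ is hyperbolic, that Proposition~\ref{p.linear}(d) applies, and that the next lemma holds. We also arrange that each step $(z,DG_\alpha(z),G_\alpha(z))$, with $z$ near $D_\alpha$ and near $\Lambda(G)$, is admissible even with $\tau/2$ in place of $\tau$.

\begin{lem}\label{l.realize}
If $g\in\mathcal N$ and $h$ is a $C^1$ function satisfying {\rm(M1)}, then $g\circ\chi_h$ is $C^1$-conjugate to an element of $\mathcal U$.
\end{lem}

\begin{proof}
By \eqref{e.available} there are smooth weights $t_k\ge0$ on $Q_i$, for $0\le k<n_i$, with $\sum t_k=1$ and $t_k\|Df^kB_i(Df^k)^{-1}\|<\epsilon$. On $Q_i$ let
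$$\chi_k(z)=z+(t_0+\dots+t_{k-1})(z)\,h(z)\,e_i ,$$
so that $\chi_0$ is the identity and $\chi_{n_i}=\chi_h$. Let $\phi=g^k\chi_{k+1}\chi_k^{-1}g^{-k}$ on the disjoint sets $g^k(Q_i)$, $0\le k<n_i$, and let $\phi$ be the identity elsewhere. For small $\eta$ and $\mathcal N$, the map $\phi$ is $C^0$-close to the identity, and $D\phi$ is close to $I+\sigma t_kDf^kB_i(Df^k)^{-1}$ with $|\sigma|\le1$. Hence $g\circ\phi\in\mathcal U$. The map equal to $g^k\chi_k\chi_h^{-1}g^{-k}$ on $g^k(Q_i)$, $1\le k<n_i$, and to the identity elsewhere conjugates $g\circ\chi_h$ to $g\circ\phi$.
\end{proof}

\begin{lem}\label{l.exists}
There is a model for which $\Lambda(G)=\cR(G)\cap V$ and $dh=\pm\xi_i$ near $Q_i'\cap V$, off $S$. Every model can be made generic by an arbitrarily small perturbation of $g$.
\end{lem}

\begin{proof}
Let $\psi\ge0$ be smooth, supported in $\inte Q_i\setminus V_0$, and equal to $3$ near $Q_i'\cap V$. Let $\zeta$ be a periodic sawtooth function with slopes $\pm1$ and values in $(1,2)$. On $Q_i$ put
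$$h(z)=\rho\min\{\zeta(\xi_i(z)/\rho),\ \psi(z)\}$$
with $\rho$ small. The corners of $h$ lie on lines parallel to $e_i$ and on curves at angle $O(\rho)$ from $e_i$. After adding a small generic constant to $\zeta$, Sard's theorem shows that they form a finite graph. The other requirements are immediate.

The second statement follows from the multijet transversality theorem~\cite{GG}, applied to the values of $g$ at $n$ distinct points. For a given sequence of branches, the condition that these points come from an orbit segment has codimension $2(n-1)$. Each visit to an edge adds $1$ to the codimension, and closing up adds $2$.
\end{proof}

\subsection{Unstable arcs}
Everything in this subsection has a counterpart for stable arcs and $G^{-1}$.

A direction at $z\in V$ is \emph{unstable} (\emph{stable}) if it is $F_0$ ($E_0$) for some admissible sequence with $z_0=z$. These directions form two compact sets that do not depend on the model. Admissible pasts and futures through the same point can be concatenated. Hence admissible steps preserve unstable directions, and no direction is both stable and unstable. By compactness and Proposition~\ref{p.linear}(b), the stable directions, the unstable directions, and (for small $\eta$) the edges of $S$ make uniformly positive angles with one another. Because of the slack $\tau/2$, the image of an unstable direction by a branch lies in the interior of the set of unstable directions.

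An arc is \emph{unstable} if every limit of directions of chords that shrink to one of its points is unstable. By Rolle's argument, every chord is parallel to such a limit at an intermediate point. It follows that short unstable arcs are uniformly Lipschitz graphs, that they cross each edge of $S$ at most once and at a definite angle, and that their non-trivial limits are unstable arcs.

Fix a generic model $G$ and a small compact neighborhood $V_1$ of $\Lambda(G)$. Let $\lambda>1$ be a rate of hyperbolicity for admissible sequences. The letter $C$ denotes constants that may depend on $G$. An \emph{$r$-orbit} is a sequence with
$$z_{j+1}=G_{\alpha_j}(z_j),\qquad\dist(z_j,D_{\alpha_j})\le r.$$
Thus $0$-orbits are true orbits. We use two standard facts.

\smallskip\noindent\emph{Distortion.} An admissible product expands unstable vectors by a factor comparable to its norm. For two nearby products, the logarithms of these factors differ by at most $C+C\sum\|A_j-A_j'\|$, as one sees by replacing one matrix at a time. In particular, a composition of branches has bounded distortion on an unstable arc whose images stay short.

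\smallskip\noindent\emph{Shadowing.} To a pseudo-orbit $(z_j)$ in $V_1$ with small jumps, of size at most $w$, attach branches with $z_j\in D_{\alpha_j}$. This is a hyperbolic sequence of smooth maps, so the shadowing and stable manifold theorems apply. If an unstable arc passes within $w$ of $z_0$ and extends a distance $Cw$ to each side, it contains the initial point of a $Cw$-orbit with the same branches that stays within $Cw$ of $(z_j)$. If there are no jumps, the distance at time $j$ is at most $Cw\lambda^{-j}$. An orbit segment of length $m$ whose ends are $w$-close is shadowed by a periodic $Cw$-orbit, with error $Cw\lambda^{-\min(j,m-j)}$.

\smallskip
A \emph{piece} of an unstable arc is a subarc $P$ together with a finite sequence of branches. We write $|P|$ for its length and $J(P)$ for the least expansion of the composition along $P$. The next result is a version of the growth lemma of billiard theory, see~\cite{CM}.

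\begin{lem}\label{l.growth}
For small $\delta>0$ the following hold for all unstable arcs $W$ of length $\ell\le\delta$.
\begin{enumerate}
\item[(a)] If $W\subset\Lambda(G)$, some iterate of $W$ contains an unstable arc of length $\delta$. The same is true for all models with the same $h$ that are $C^0$-close to $G$.
\item[(b)] The points of $W$ that stay in $V_1$ up to time $n$ and are then within $t$ of $S$, or of a given point, have measure at most $Ct$.
\end{enumerate}
If a compact set $Y\subset V_1$ contains no unstable arc, there are a neighborhood $V_Y$ of $Y$ and $c>0$ such that:
\begin{enumerate}
\item[(c)] The points of $W$ that stay in $V_1$ up to time $n$, and in $V_Y$ from time $n$ to time $n+k$, have measure at most $Ce^{-ck}$.
\item[(d)] For each $\gamma>0$ there are $r>0$ and $C_\gamma$ such that, for $0<\vartheta<1$, every infinite $r$-orbit in $V_Y$ starting on $W$ follows one of at most $C_\gamma\ell^{-\gamma}\vartheta^{c-1}$ pieces. These pieces satisfy $J(P)\ge1/(\vartheta\ell)$ and $|P|\le\vartheta\ell$, and their successive images have length $O(\delta)$. This remains true, with the same constants, after a $C^2$ perturbation of $g$ that is small in terms of $\gamma$.
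\end{enumerate}
\end{lem}

\begin{proof}
For a short unstable arc $W'$, the sets $\{z\in W':\dist(z,D_\alpha)\le r\}$ are covered by at most $N_0$ subarcs, each labelled by its $\alpha$, of total length at most $|W'|+Cr$. Here $N_0$ depends only on $h$. One subarc is enough if $\dist(W',S)>r$.

Choose $n_0$ such that $n_0$ admissible steps expand unstable vectors by more than $6N_0^2$. No orbit meets $S$ three times. So for small $\delta$ and $r$, the images of an arc of length at most $\delta$ come within $r$ of $S$ at no more than two out of $n_0$ consecutive times. The arc therefore falls into at most $N_0^2$ pieces. This persists under $C^0$-small changes of $G$. Taking $r=0$ and always following the longest image proves (a).

We now define generations of pieces of $W$. To pass to the next generation, iterate $n_0$ times as above, discarding the pieces whose image misses $V_1$. Then divide the images longer than $\delta$ into arcs of length in $[\delta/2,\delta]$, and call the resulting pieces \emph{long}. For generation $k$ let
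$$Z_k=\sum J(P)^{-1},\qquad M_k=\sum|P|,\qquad L_k=\sum_{P\text{ long}}|P|.$$
We have $M_k\le\delta Z_k$. By bounded distortion, $J(P)^{-1}\le C|P|$ for long pieces. Hence
\begin{equation}\label{e.growth}
Z_{k+1}\le\tfrac12Z_k+C_1L_{k+1},\qquad M_{k+1}\le M_k+C_1rZ_k .
\end{equation}
For $r=0$ this gives $L_k\le M_k\le\delta$ and $Z_k\le C$. Each piece of the last generation before time $n$ contributes at most $Ct/J(P)$ to the set in (b), which proves (b).

Now let $Y$ be as in the statement. By compactness there is a neighborhood $V_Y$ such that every unstable arc with length in $[\delta/2,\delta]$ has a subarc of some fixed length disjoint from $V_Y$. To follow the $r$-orbits in $V_Y$, we delete such a subarc from the image of each long piece when it is created. The first inequality in \eqref{e.growth} still holds with a larger $C_1$, and the second becomes
$$M_{k+1}\le M_k+C_1rZ_k-c_1L_{k+1}$$
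with $c_1>0$. Put $a=c_1/C_1$ and take $r\le a/(4C_1)$. Then
$$M_{k+1}+aZ_{k+1}\le M_k+\tfrac34aZ_k .$$
Since $M_k\le\delta Z_k$, both $M_k$ and $Z_k$ decay exponentially, uniformly in $W$. Applying this to the pieces present at time $n$ gives (c).

In generation $k$ we have $J(P)\le e^{Ck}$. So for small $c$ the sum of $J(P)^{c-1}$ over all generations is bounded. Consequently, for $T\ge1$, every infinite $r$-orbit in $V_Y$ follows one of at most $CT^{1-c}$ pieces with $T\le J(P)\le CT$.

To get (d), choose $n_1$ with $N_0^2\le\lambda^{\gamma n_1}$. Choose $\delta_1\le\delta$ and $r$ so that the images of arcs shorter than $\delta_1$ come within $r$ of $S$ at most twice in $n_1$ steps. If $\ell<\delta_1$, iterate $W$ without subdividing, and stop each piece when $\ell J(P)$ becomes comparable to $\delta_1$. This takes at most $\log_\lambda(C/\ell)$ steps, so it produces at most $C_\gamma\ell^{-\gamma}$ pieces. Then apply the previous count to the image of each piece, with $T=C_\gamma/\vartheta$. Every estimate used is stable under $C^2$-small perturbations of $g$.
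\end{proof}

\section{Models with no stable or unstable arcs}\label{s.holes}

The goal of this section is the following.

\begin{prop}\label{p.noarcs}
There is a generic model $G$ such that $\Lambda(G)$ contains no stable arc and no unstable arc.
\end{prop}

The proof has three parts. We find periodic orbits that are almost dissipative, we turn them into sinks, and we check that every unstable arc meets their basins. Throughout, $G$ is a generic model with $h$ as in the first statement of Lemma~\ref{l.exists}.

\subsection{Periodic orbits}

\begin{lem}\label{l.periodic}
Let $W\subset\Lambda(G)$ be an unstable arc, $\beta>0$, and $N\ge1$. There is a periodic point $p$ of minimal period $m>N$, whose orbit lies in $V_1$, avoids $S$, and meets a cell, such that $|\det DG^m(p)|\le e^{\beta m}$ and an iterate of $W$ crosses $W^s_{loc}(p)$.
\end{lem}

\begin{proof}
The periodic orbits in $V_1$ of period at most $N$ avoid $S$ and are hyperbolic, so there are finitely many. Let $S^+$ be their union with $S$. Let $Y$ be the maximal invariant set in $V_1\setminus\bigcup\inte Q_i'$. It is totally disconnected by Proposition~\ref{p.linear}(c) and (d), so Lemma~\ref{l.growth} gives a neighborhood $V_Y$.

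Replacing $W$ by the image of a subarc, we can assume that its small translates are unstable arcs. Let $U$ be a strip of width $r'$ swept out by translates of the middle third of $W$. Given $r$ and $k$, call a time $n$ \emph{bad} for $z\in U$ if one of the following happens before the orbit of $z$ leaves $V_1$:
\begin{itemize}
\item $\dist(G^jz,S^+)<r\lambda^{-|j-n|/2}$ for some $j\ge0$;
\item $G^jz\in V_Y$ for all $n\le j\le n+k$.
\end{itemize}
Otherwise call it \emph{good}. By Lemma~\ref{l.growth}(b) and (c), the proportion of $U$ for which $n$ is bad is at most $C(r+e^{-ck})$, uniformly in $n$ and $r'$. Let $\beta'\ll\beta$, choose $r$ and $k$ so that this proportion is less than $\beta'/10$, and then take $r'\ll r$.

Since $\int_U|\det DG^n|\le\operatorname{area}(M)$, almost every $z\in U$ satisfies $|\det DG^n(z)|\le n^2$ for large $n$. By Fatou's lemma we can choose such a $z$ for which $0$ is good and the bad times have lower density less than $\beta'$.

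As long as the orbit of $z$ stays in $V_1$, it is shadowed with error $Cr'\lambda^{-j}$ by a $Cr'$-orbit starting on $W$. This is a true orbit because $0$ is good, so it lies in $\Lambda(G)$. Hence the orbit of $z$ never leaves $V_1$, and it is shadowed forever by the orbit of a point $z'\in W$.

Cover $V_1$ by $q$ balls of radius $r'$. Take $n$ large such that $[0,n]$ contains fewer than $\beta'n$ bad times. From the first good time go to the last good time in $[0,n]$ at which the orbit is in the same ball, then move to the next good time, and repeat. We get at most $q$ disjoint intervals that cover all good times.

Fix $k'\gg k$. For large $n$, the intervals longer than $k'$ cover all but $2\beta'n$ of the times, so the sum of $\log|\det DG|$ over them is at most $C\beta'n$. On one of them, $[n_1,n_2]$, the average is therefore at most $\beta/2$.

Close up this segment by shadowing. Since $n_1$ and $n_2$ are good, the periodic $Cr'$-orbit obtained is a true orbit and avoids $S^+$. In particular its minimal period exceeds $N$. Its determinant satisfies the required bound. It is not contained in $Y$, so it meets a cell.

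Let $p$ be its point near $G^{n_1}z$. Since $n_1$ and $n_2$ are good, $p$ has a smooth local stable manifold of size $r/C$. For the same reason $G^{n_1}(W)$ contains an unstable arc extending a distance $r/C$ to each side of $G^{n_1}z'$. This point is within $Cr'$ of $p$, so the two arcs cross.
\end{proof}

Crossings are understood topologically, so they persist under $C^0$-small perturbations. The unstable arcs in $\Lambda(G)$ with diameter in $[\delta/C,\delta]$ form a compact family. Hence finitely many periodic orbits from Lemma~\ref{l.periodic} suffice for all of them. We take $\beta$ small and then $N$ large; in particular $N$ exceeds the number $n_0$ from the proof of Lemma~\ref{l.growth}.

At each point of these orbits compose $G$ with a radial contraction, supported in a tiny ball, whose derivative at the center is $e^{-\beta}I$. We do this in a chart that straightens the local stable manifold, which is therefore preserved. The perturbation of $g$ has $C^1$ size $O(\beta)$ and arbitrarily small $C^0$ size, and it makes $|\det DG^m(p)|\le1/10$. Do the symmetric construction for stable arcs, using orbits of larger periods.

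Let $G_1$ be the resulting model. By Lemma~\ref{l.growth}(a) and the semicontinuity of the chain recurrent set,
\begin{equation}\label{e.cross}
\begin{gathered}
\text{every unstable arc in $\Lambda(G_1)$ has an iterate that crosses}\\
\text{the local stable manifold of one of the selected dissipative saddles,}
\end{gathered}
\end{equation}
and symmetrically for stable arcs.

\subsection{Creation of a sink}
Take a selected dissipative orbit. By Proposition~\ref{p.linear}(c) it has a point $p$ at a reversing time. Let $B=e\otimes\xi$ be the shear of its cell. Near $p$ the function $h$ is affine, with $dh=\sigma\xi$ and $\sigma=\pm1$.

Write the return map near $p$ as $\Psi\circ\chi_h$ with $\Psi$ smooth. Let $a$ and $b$ be the trace and determinant of its derivative at $p$, and let $\mu=\xi(D\Psi\,e)$. Changing the sign of $\sigma$ changes the trace to $a'=a-2\sigma\mu$. For large $N$,
$$|a|\ge10,\qquad|b|\le1/10,\qquad aa'<0 .$$
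Indeed, the eigenvalue on $F$ is large and the one on $E$ is small. The map $I-2\sigma B$ multiplies the $F$-component of a vector of $F$ by a negative number. This number is bounded away from zero, because the sequence with one sign changed is admissible.

In particular $\mu\ne0$, so $s(z)=\xi(z-p)$ and $y=s\circ\Psi^{-1}$ are coordinates near $p$. Every map $\chi_h$ preserves $s$. The return map is therefore
$$(s,y)\mapsto(as-by+O(s^2+y^2),\ s).$$

Let $\eta_2\ll\eta_1\ll\eta$, and choose the following functions.
\begin{itemize}
\item $\zeta$ is a periodic sawtooth with slopes $(1-\eta_1)a$ and $a'$, with $\zeta(0)=0$ and $|\zeta|\le\eta_2$.
\item $\psi_0$ is smooth, even, compactly supported, equal to $1$ on $[-3,3]$, and monotone on each half-line, with $|\psi_0'|\le\eta_2$. We put $\psi(s,y)=\psi_0(s)\psi_0(y)$.
\item $\psi_1$ is smooth, monotone on each half-line, equal to $0$ for $|y|\le3/2$ and to $1$ for $|y|\ge2$.
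\end{itemize}
Let $H(s,y)$ be the median of the three numbers
$$a(s-\psi(s,y)),\qquad\psi_1(y)\zeta(s),\qquad a(s+\psi(s,y)).$$
It always lies between $a(s-1)$ and $a(s+1)$, and it equals $as$ outside the support of $\psi$. For small $\rho$ let $H_\rho(s,y)=\rho H(s/\rho,y/\rho)$, and add $(H_\rho-as)/\mu$ to $h$. The return map becomes
\begin{equation}\label{e.henon}
(s,y)\mapsto(H_\rho(s,y)-by+O(s^2+y^2),\ s).
\end{equation}
We use this formula on a fixed small square $[-\rho_0,\rho_0]^2$, on which the error is at most $\frac1{10}\max(|s|,|y|)$.

Let $s_0=1+1/(10|a|)$ and $T_\rho=\{|s|\le s_0\rho,\ |y|\le3\rho\}$. The new corners lie in a lens contained in $\{|s|\le s_0\rho,\ |y|\le C\rho\}$. They form a graph with a bounded number of edges, which are almost parallel to $e$ because $\eta_2\ll\eta_1$. To separate the two outer branches as in (M2), we also add to $S$ the segments of $\{s=0\}$ that join the tips of the lens to the boundary of the old domain $D_\alpha$. The map is smooth across these segments.

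The new function satisfies (M1). Outside $T_\rho$, each new branch has $\partial_yH$ close to $0$ and $\partial_sH$ close to $a$ or to $a'$, which means that its differential is close to $\pm\xi$. For small $\rho$ we have three further properties.

\smallskip
(i) \emph{The point $p$ is a hyperbolic sink, and $T_\rho$ lies in its basin.} On $T_\rho$ we have $|H_\rho|\le\rho/10$. So $T_\rho$ is mapped into $\{|s|\le\rho/2,\ |y|\le s_0\rho\}$. This set is forward invariant, $H_\rho$ vanishes on it, and the second iterate of \eqref{e.henon} contracts it. In particular (M3) holds.

\smallskip
(ii) \emph{A path in $[-\rho_0,\rho_0]^2$ that joins the sides $s=\pm\rho_0$ has an iterate that meets $T_\rho$.} Suppose that a path crosses $[-u,u]^2$ in this way, with $u\ge3\rho$. At $|s|=u/2$ we have $|H_\rho|\ge10(u/2-\rho)\ge5u/3$, and $H_\rho$ has the sign of $as$. So the image of the path contains a path crossing $[-u/2,u/2]^2$. Once $u<3\rho$, a point of the path with $s=0$ lies in $T_\rho$.

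\smallskip
(iii) \emph{For fixed $R$, two visits of a chain recurrent orbit other than that of $p$ to $\{|s|\le s_0\rho,\ |y|\le R\rho\}$ are separated by a time that tends to infinity as $\rho\to0$.} By (i), at such a visit $|y|\ge\max(|s|,3\rho)$. The preimage of a point with this property is $(y,y_-)$, where $|H_\rho(y,y_-)|\ge6|y|$. Then \eqref{e.henon} forces $|y_-|>|y|$. So the preimage has the same property and lies outside the strip $|s|\le s_0\rho$. This continues until the backward orbit leaves the fixed square, which takes a time of order $\log(1/\rho)$.

\subsection{Proof of Proposition~\ref{p.noarcs}}
Make this modification at all selected dissipative orbits. The map $G_1^{-1}$ is conjugate to $g^{-1}\circ\chi_h^{-1}$, and $\chi_h^{-1}$ is again a displacement along the $e_i$, whose slope near the selected points is $\mp\xi_i$. So the same modification, applied to the inverse, turns the other selected orbits into sources. Finally make the model generic by a perturbation so small that (i)--(iii) persist. Call the result $G_\rho$. It tends uniformly to $G_1$ as $\rho\to0$.

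We claim that there is $\delta'>0$ such that, for small $\rho$, every unstable arc in $\Lambda(G_\rho)$ has an iterate containing an unstable arc of length $\delta'$. Take $\delta'\le\delta$ so small that in $n_0$ steps an arc shorter than $\delta'$ meets the new corners at most once. When this happens, cut it at $s=\pm s_0\rho$. The two outer parts meet no new corner. The middle part lies in a box as in (iii), with $R$ independent of $\rho$, and it is cut into a bounded number of pieces.

Follow the longest image. The old corners and the cut into three parts cost a factor of at most $3N_0^2$, so the length doubles every $n_0$ steps, except for a bounded loss whenever a middle part is chosen. By (iii) the frequency of these losses tends to zero with $\rho$. This proves the claim.

Suppose that $\Lambda(G_\rho)$ contains an unstable arc for arbitrarily small $\rho$. By the claim, there are such arcs $W_\rho$ converging to an unstable arc $W\subset\Lambda(G_1)$. By \eqref{e.cross} and the inclination lemma, some iterate $G_1^n(W)$ crosses one of the squares $[-\rho_0,\rho_0]^2$ from side to side, with room to spare. So does $G_\rho^n(W_\rho)$ for small $\rho$. By (i) and (ii), an iterate of $W_\rho$ then meets the basin of a sink. This is impossible for a subset of $\Lambda(G_\rho)$. Stable arcs are excluded in the same way. \qed

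\section{Hyperbolic diffeomorphisms}\label{s.singular}

Let $G$ be given by Proposition~\ref{p.noarcs}. Then Lemma~\ref{l.growth}(d) applies to $Y=\Lambda(G)$ in both directions of time. Let $V_2$ be a small compact neighborhood of $\Lambda(G)$ inside the interior of $V_Y$.

In this section we move $\Lambda(G)$ off $S$ in two steps. We first exclude early returns to $S$, and then slide $S$ along itself. The main theorems follow.

\subsection{Exclusion of early returns}
Given $\kappa>0$, call a model with the same $h$ as $G$ \emph{$w$-bad} if some bi-infinite $w$-pseudo-orbit in $V_2$ comes within $w$ of a vertex of $S$, or comes within $w$ of $S$ at two different times at most $\kappa\log(1/w)$ apart.

\begin{lem}\label{l.exclusion}
There are $\kappa>0$ and a smooth family of diffeomorphisms $\Phi_t$, with $t$ in a small cube about $0\in\mathbb R^q$ and $\Phi_0=\mathrm{id}$, such that the measure of the set of $t$ for which $G_t=\Phi_t\circ G$ is $w$-bad tends to zero with $w$.
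\end{lem}

\begin{proof}
Let $m_0$ be large in terms of the constants of hyperbolicity and transversality. No periodic orbit meets $S$. So $S\cap V_2$ is covered by small open balls $U_1,\dots,U_q$ such that each $3U_i$ is disjoint from its first $m_0$ iterates. Let $X_i$ be a smooth vector field supported in $G(2U_i)$, with $|X_i|\le1$, which on $G(U_i)$ has norm one and makes a definite angle with all stable directions. Let $\Phi_t$ be the time-one map of $\sum t_iX_i$.

Let $G_t$ be $w$-bad. Index the pseudo-orbit so that $z_0$ is within $w$ of $S$, and either $z_0$ is within $w$ of a vertex, in which case we put $k=0$, or $z_{-k}$ is within $w$ of $S$ for some $1\le k\le\kappa\log(1/w)$. We assign to it a \emph{type}, made of two kinds of data.

The first consists of $k$, an index $i$ with $z_0\in U_i$, the edges or vertex involved, and the branches and positions of $z_{-k},\dots,z_0$ up to a small fixed precision. There are at most $Cw^{-C\kappa}$ possibilities.

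For the second, fix a small $r$ allowed by Lemma~\ref{l.growth}(d) for $\gamma=1$, and take the cube much smaller than $r$. Then $(z_j)_{j\ge0}$ is a pseudo-orbit of $G$ with jumps much smaller than $r$. It is shadowed by an $r$-orbit of $G$ with the same branches, starting on one of finitely many fixed unstable arcs. We record a piece with $J(P)\ge1/w$ that this $r$-orbit follows. There are at most $Cw^{c-1}$ possibilities.

Let $t$ and $t'$ differ only in the $i$-th coordinate, and suppose that they have pseudo-orbits $(z_j)$ and $(z_j')$ of the same type, with index $i$. Put $\Delta=|t-t'|$. We claim that
\begin{equation}\label{e.delta}
\Delta\le Cw',\qquad\text{where } w'=w^{1-c/2}.
\end{equation}
By Fubini's theorem, the bad parameters then have measure at most $Cw^{c/2-C\kappa}$, which proves the lemma for small $\kappa$.

Let $n$ be the number of branches of the piece, and let $v_j=z_j'-z_j$. For $-k\le j<n$ the two points are close and use the same branch. Hence
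$$v_{j+1}=A_jv_j+b_j+O(w),$$
where $(A_j)$ is admissible and $b_j$ is the effect of the change of parameter. We have $|b_j|\le2\Delta$ for all $j$, and $b_j=0$ for $0<|j|\le m_0$.

Extend $(A_j)$ to a bi-infinite admissible sequence, and write $v=v^s+v^u$ according to its splitting. Then $|b_0^u|\ge\Delta/C$. By the distortion estimate, $A_{n-1}\cdots A_0$ expands $F_0$ by at least $C^{-1}e^{-Crn}/w$. Since $n=O(\log(1/w))$, this is at least $1/w'$ if $r$ and $w$ are small. Solving the unstable component backward from time $n$ gives
\begin{equation}\label{e.unstable}
|v_0^u|\ge\Delta/C-C\lambda^{-m_0}\Delta-Cw',\qquad|v_{-k}^u|\le C(\Delta+w').
\end{equation}

If $k=0$, then $|v_0|\le2w$. If $k\ge1$, the vectors $v_{-k}$ and $v_0$ are within $2w$ of short chords of the two edges. For $1\le k\le m_0$ the terms $b_j$ with $-k\le j<0$ vanish, so the transversality in the definition of a generic model gives $|v_0|=O(w)$.

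For $k>m_0$ we use that $S$ is transverse to the stable and to the unstable directions. The first gives $|v_{-k}|\le C|v_{-k}^u|+Cw\le C(\Delta+w')$. Solving the stable component forward then gives $|v_0^s|\le C\lambda^{-m_0}\Delta+Cw'$. The second gives $|v_0|\le C|v_0^s|+Cw$.

In all cases $|v_0|\le C\lambda^{-m_0}\Delta+O(w')$, where the constants multiplying $\Delta$ do not depend on $m_0$. Together with \eqref{e.unstable} this proves \eqref{e.delta}.
\end{proof}

\subsection{Sliding the singular set}

\begin{prop}\label{p.slide}
There is a model $G'$ with $\Lambda(G')\cap S=\emptyset$.
\end{prop}

\begin{proof}
Choose $\epsilon_1>0$ so that perturbations of $g$ of $C^1$ size $O(\epsilon_1)$ stay in $\mathcal N$. Let $\gamma>0$ be small in terms of $\epsilon_1$, $\kappa$, $c$, and $G$. Shrink the cube so that Lemma~\ref{l.growth}(d) holds with this $\gamma$ for all $G_t$.

By Lemma~\ref{l.exclusion} there is an interior parameter $t_0$ such that $\Lambda(G_{t_0})$ contains no vertex of $S$. Let $V_3\subset V_2$ be a compact neighborhood of $\Lambda(G_{t_0})$ without vertices. All models obtained from $G_{t_0}$ by the $C^0$-small perturbations below have $\Lambda\subset V_3$. By the lemma again, for every small $w$ there is $t$ close to $t_0$ such that $G_t$ is not $w$-bad. From now on we write $G$ for this $G_t$.

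Let $L_0\ge2$ bound the Lipschitz constants of $G^{\pm1}$ and the $C^2$ norms of the branches. Let $m=\lfloor\kappa'\log(1/w)\rfloor$, where $\kappa'\le\kappa/2$ is a fixed number so small that $L_0^{2m}\le w^{-1/2}$. Put
$$\vartheta=w^{6\gamma/c},\qquad N=\lceil10\,\epsilon_1^{-1}\log(1/\vartheta)\rceil,\qquad d=w^3L_0^N .$$
Then $L_0^N/\vartheta=w^{-O(\gamma)}$. So for small $\gamma$ and $w$ we have $N<m$ and
\begin{equation}\label{e.scales}
d\ll\vartheta w^3\lambda^m,\qquad d\,L_0^{10N}\ll w^2 .
\end{equation}

Let $S_1$ be the set of points of $S$ that lie on a bi-infinite $w^2$-pseudo-orbit in $V_3$, and let $U$ be its $3w^2$-neighborhood. For $|j|\le2m$, the orbit of a point of $U$ stays within $w/2$ of such a pseudo-orbit. Since $G$ is not $w$-bad, it stays at distance at least $w/2$ from $S$ for $0<|j|\le2m$. Therefore
\begin{equation}\label{e.disjoint}
\text{the sets $G^j(U)$, $|j|\le m$, are pairwise disjoint.}
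\end{equation}

\smallskip\noindent\emph{Gaps.}
Let $I\subset S$ be an interval of length $w^3$ within $2w^2$ of $S_1$. Since $S$ is transverse to the stable directions, $G^m(3I)$ is a smooth unstable arc, of length $\ell\ge w^3\lambda^m/C$, and $G^m$ has bounded distortion on $3I$.

Suppose that a forward pseudo-orbit in $V_3$ with jumps at most $L_0d$ starts on $G^m(I)$. By shadowing, its initial point is within $Cd$ of one of the pieces of $G^m(3I)$ given by Lemma~\ref{l.growth}(d). By \eqref{e.scales}, $Cd<\vartheta\ell$. These pieces have length at most $\vartheta\ell$, and their number is at most
$$C_\gamma\ell^{-\gamma}\vartheta^{c-1}\le C_\gamma w^{3\gamma}/\vartheta=o(1/\vartheta).$$
So $I$ contains an interval $I^+$ of length at least $\vartheta w^3/C$ such that no such pseudo-orbit starts on $G^m(I^+)$. Symmetrically, $I$ contains an interval $I^-$ of the same size such that no backward pseudo-orbit of this kind starts on $G^{-m}(I^-)$.

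\smallskip\noindent\emph{The slide.}
Divide the edges of $S$ near $S_1$ into consecutive intervals $I$ of length $w^3$. Select $I^-$ and $I^+$ alternately in them. Let $Y$ be a smooth vector field tangent to $S$ and supported within $w^2$ of $S_1$, with $|Y'|\le\epsilon_1$ and $|Y|\le\epsilon_1w^3$, which within $w^2/2$ of $S_1$ has the following properties:
\begin{itemize}
\item it vanishes at the midpoints of the selected intervals;
\item it points from the midpoint of each $I^-$ toward those of the two neighboring intervals $I^+$;
\item its norm is at least $\epsilon_1/4$ times the distance to the nearest midpoint.
\end{itemize}
Write $Y^s$ for its flow. By the choice of $N$, every $z\in S_1$ either lies in a selected $I^-$ or has $Y^N(z)$ in a selected $I^+$.

For $1\le j\le N$ push $Y$ forward to the curve $G^j(S\cap U)$. The resulting field has norm at most $\epsilon_1d$. Its derivative along the curve is at most $\epsilon_1+o(1)$, because the terms coming from the second derivative of $G^j$ are multiplied by $|Y|$ and are negligible by \eqref{e.scales}.

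Again by \eqref{e.scales}, the tubular neighborhood of radius $d$ of the support of this field is embedded and contained in $G^j(U)$. Extend the field constantly along the normals, and cut it off at distance $d$. The extension has $C^1$ norm $O(\epsilon_1)$. By \eqref{e.disjoint} these $N$ extensions have disjoint supports. Let $\phi$ be the time-one map of their sum. Then $G'=\phi\circ G$ is a model, and its orbits are $d$-pseudo-orbits of $G$. For $z\in S_1$, \eqref{e.disjoint} gives
$$G'^m(z)=G^m(Y^N(z)),\qquad G'^{-m}(z)=G^{-m}(z).$$

Suppose that $z\in S\cap\Lambda(G')$. Its orbit stays in $V_3$, so $z\in S_1$. If $z$ lies in a selected $I^-$, its backward orbit contradicts the choice of $I^-$. Otherwise $Y^N(z)$ lies in a selected $I^+$, and its forward orbit contradicts the choice of $I^+$.
\end{proof}

\subsection{Proof of Theorem~A}
Hyperbolicity is an open condition, Anosov diffeomorphisms are hyperbolic, and the diffeomorphisms of Proposition~\ref{p.generic} are dense. So it is enough to find a hyperbolic element in the neighborhood $\mathcal U$ fixed in Section~\ref{s.shears}.

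Let $G'=g\circ\chi_h$ be given by Proposition~\ref{p.slide}. Its chain recurrent set consists of a hyperbolic set in $V_0$, finitely many hyperbolic sinks and sources, and $\Lambda(G')$. All three are disjoint from $S$, so $G'$ is smooth near them. The set $\Lambda(G')$ is hyperbolic by Proposition~\ref{p.linear}(a).

Mollify $h$ in a small neighborhood of $S$. We obtain smooth functions $\tilde h$ that converge uniformly to $h$ and agree with $h$ on a fixed neighborhood of $\cR(G')$. They satisfy (M1), since that condition is convex. By semicontinuity, the chain recurrent set of the diffeomorphism $g\circ\chi_{\tilde h}$ lies in an arbitrarily small neighborhood of $\cR(G')$, where the two maps coincide. It is therefore hyperbolic. By Lemma~\ref{l.realize}, $g\circ\chi_{\tilde h}$ is $C^1$-conjugate to an element of $\mathcal U$, which is then hyperbolic as well. \qed

\subsection{Proof of Theorem~B}
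Let $f$ be hyperbolic. There is $r>0$ such that, for $x\in\cR(f)$, the only point whose full orbit stays $r$-close to that of $x$ is $x$ itself. The set $\cR(f)$ has full measure for every invariant measure, and by \cite[Section~2]{LVY} this implies that $f$ is $h$-expansive. Theorem~\ref{t.bff} gives a principal symbolic extension.

Hyperbolic diffeomorphisms are open and dense on surfaces by Theorem~A, and the same is classical on the circle. If $\dim M\ge3$, the diffeomorphisms with a symbolic extension are not residual, by Theorem~\ref{t.asaoka}. \qed

\end{document}
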